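# The group of automorphisms of the group algebra of an arithmetic subgroup of $\mathrm{PSL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an arithmetic subgroup of $\mathrm{PSL}_n(F)$, where $F$ is a number field. Suppose that $n\ge4$, or that $n\ge2$ and the ring of integers of $F$ has infinitely many units. For an arbitrary field $K$, it is proved that every group basis of the algebra $K\Gamma$ is conjugate to $\Gamma$ up to scalars. This determines the automorphisms of $K\Gamma$:
$$\mathrm{Out}(K\Gamma)\simeq \mathrm{Hom}(\Gamma,K^*)\rtimes \mathrm{Out}(\Gamma).$$
It follows that the Zassenhaus problem on conjugacy of group bases and the isomorphism problem for group rings have positive answers for these groups, the latter over every commutative coefficient ring.

*Key Words: group algebra, group basis, automorphism, isomorphism problem, arithmetic group, Steinberg module, Tits building.*

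*Mathematics subject classification 2020: 16S34, 16W20, 20C07, 11F75, 22E40.*

**Contents**

1. Introduction.
2. Preliminaries on graded bimodules.
3. A criterion for two group bases to be conjugate.
4. The Tits building as a complex of bimodules.
5. The bimodules of lines and hyperplanes.
6. The group bases of the algebra $K\Gamma$.
7. The group $\mathrm{Aut}_{K\text{-alg}}(K\Gamma)$ and the isomorphism problem.

## 1. Introduction

The following notation is fixed: $K$ is a field of any characteristic; $\otimes=\otimes_K$; modules are left modules unless stated otherwise; $R^*$ is the unit group of a ring $R$; $F$ is a number field of degree $e$; $\mathcal O$ is its ring of integers; and $\rho$ is the rank of $\mathcal O^*$, so that $\rho<e$. The letter $\Gamma$ denotes a subgroup of $\mathrm{PSL}_n(F)$ commensurable with the image of $\mathrm{SL}_n(\mathcal O)$, and we assume that
$$n\ge4,\qquad\text{or}\qquad n\ge2\ \text{ and }\ \rho>0. \tag{$*$}$$
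Examples are the subgroups of finite index in $\mathrm{PSL}_n(\mathbb Z)$, $n\ge4$, and in the Hilbert modular groups. We put $A:=K\Gamma$, and $\varepsilon:A\to K$ is the augmentation.

*Definition.* A **group basis** of $A$ is a subgroup $\Lambda$ of $A^*$ which is a $K$-basis of $A$. It is **normalized** if $\varepsilon(\Lambda)=\{1\}$. The same terms are used for $\mathbb Z\Gamma$.

There are three classical questions about a group ring (see the survey [MR]):

- Higman's *isomorphism problem* asks whether all group bases are isomorphic.
- The *Zassenhaus problem* asks whether all normalized group bases are conjugate.
- The *automorphism problem* asks whether all automorphisms arise from units, characters and automorphisms of the group.

For integral group rings of finite nilpotent groups, with conjugation by rational units, the answers are positive by work of Roggenkamp and Scott [RS]; see also Weiss [We]. For general finite groups they are negative [Kl], [He].

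For infinite groups the standard method, due to Higman [Hi], is to show that every unit is a scalar multiple of a group element. This works for locally indicable groups and for orderable groups. Gardam [G1], [G2] showed that torsion-free groups can have other units, and this happens for some of the torsion-free groups $\Gamma$ considered here (Section 7).

The same questions for group von Neumann algebras go back to Connes [Co], with lattices of higher rank as the motivating examples. Positive answers are known for certain wreath products and wreath-like products [IPV], [CIOS]. Property (T) alone is not sufficient; see [Zh] and the concurrent work of OpenAI cited there.

We answer the three algebraic questions for all groups $\Gamma$ satisfying $(*)$.

- (Theorem 6.1) *Every group basis of $K\Gamma$ is equal to $\{\chi(g)ugu^{-1}\mid g\in\Gamma\}$ for some $u\in(K\Gamma)^*$ and $\chi\in\mathrm{Hom}(\Gamma,K^*)$.*
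- (Theorem 7.1) $\mathrm{Out}(K\Gamma)\simeq\mathrm{Hom}(\Gamma,K^*)\rtimes\mathrm{Out}(\Gamma)$.
- (Corollary 7.2) *Every normalized group basis of $\mathbb Z\Gamma$ is conjugate to $\Gamma$ by a unit of $\mathbb Z\Gamma$.*
- (Corollary 7.3) *For each nonzero commutative ring $R$, the $R$-algebra $R\Gamma$ determines $\Gamma$ among all groups.*

The group $\Gamma$ may have torsion of order divisible by the characteristic of $K$, and no involution is assumed to be preserved. As far as we know, the group bases and the automorphisms had not been determined for any of these groups. Nothing is claimed about operator algebra completions.

The proof runs as follows. A normalized group basis $\Lambda$ gives a second notion of grading for $A$-bimodules. We single out certain bimodules by properties that involve only the augmented algebra $A$; such bimodules are then graded by $\Lambda$ as well as by $\Gamma$. The first one is the dualizing bimodule $\Theta$, which is built from the Steinberg module. Up to a scalar, there is only one nonzero extension class of $A$ by $\Theta$ in degree $n-1$. This gives:

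- (Proposition 4.3) *The complexes of bimodules attached to the Tits building by $\Gamma$ and by $\Lambda$ are isomorphic in the derived category.*

For $n=2$ this complex is a single permutation bimodule. For $n\ge3$ an isomorphism in the derived category does not identify the individual terms. However, after tensoring with $\Theta$, the terms attached to lines and hyperplanes are separated from the others by homological dimension. This leads to the main step:

- (Proposition 5.6) *For $n\ge3$, the permutation bimodules of an orbit of lines and of an orbit of hyperplanes in $F^n$ have $\Lambda$-gradings.*

On these bimodules the two groups define the same interchange of tensor factors, and this forces them to be conjugate.

The external inputs are the duality theorem of Borel and Serre [BS] and a theorem of Reeder [Re]. The bimodule $\Theta$ is the one familiar from Van den Bergh duality [VdB]. Recovering a building at infinity is the strategy of Mostow [Mo]. Comparing the comultiplications of two group bases is an idea of Ioana, Popa and Vaes, and Proposition 3.1 is an algebraic version of their criterion in [IPV, Section 3].

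Sections 2 and 3 contain the general algebra, and Sections 4 and 5 the arithmetic. The main theorem is proved in Section 6. Section 7 gives its consequences and discusses the cases excluded by $(*)$.

## 2. Preliminaries on graded bimodules

Until the end of Section 5, $\Lambda$ is a normalized group basis of $A$, and $G$ stands for either $\Gamma$ or $\Lambda$. Both groups define the same trivial module $K$. Bimodules are modules over $A^{\mathrm{env}}:=A\otimes A^{op}$, and $\mathrm{Hom}$ and $\mathrm{End}$ without a subscript refer to bimodule maps. We write $X^k$ for the $k$th tensor power of a bimodule $X$ over $A$.

**Gradings.** A $G$-grading of a bimodule is a decomposition $X=\bigoplus_{g\in G}X_g$ with $gX_hg'=X_{ghg'}$. For a module $W$, let $W[G]:=W\otimes KG$, with
$$g(w\otimes h)g'=gw\otimes ghg',\qquad g,h,g'\in G.$$
The **reduction** of a bimodule $X$ is $\overline X:=X\otimes_AK$, and its **left reduction** is the right module $K\otimes_AX$. Neither depends on $G$. A $G$-graded bimodule is determined by $X_1$ with the conjugation action of $G$. This gives the following facts.

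**(G1)** Reduction is an equivalence from the category of $G$-graded bimodules and degree-preserving maps to the category of modules, with inverse $W\mapsto W[G]$. Left reduction is an equivalence onto right modules. A basis of $X_1$ is a basis of $X$ over $A$ on either side.

**(G2)** The functor $W\mapsto W[G]$ is induction along the diagonal $G\to G\times G$. Hence
$$\mathrm{Ext}^i_{A^{\mathrm{env}}}(W[G],Y)=\mathrm{Ext}^i_A(W,Y^{ad}),$$
where $Y^{ad}$ is $Y$ with $G$ acting by conjugation. If $Y$ is projective or injective, then so is $Y^{ad}$.

**(G3)** We have $W[G]\otimes_AV=W\otimes V$ and $W[G]\otimes_AV[G]=(W\otimes V)[G]$, where $G$ acts diagonally on $W\otimes V$. So, for $G$-graded $X$ and $Y$, there is a bimodule isomorphism
$$c_G:X\otimes_AY\to Y\otimes_AX,\qquad x\otimes y\mapsto y\otimes x\quad(x\in X_1,\ y\in Y_1),$$
called the **flip**. It is natural for degree-preserving maps, and it is the identity if one factor is $A$.

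A bimodule map between $\Lambda$-graded bimodules is called **homogeneous** if it preserves the $\Lambda$-degree. An arbitrary bimodule map $f:X\to Y$ between them has a *homogeneous part*, which sends $x\in X_\lambda$ to the component of $f(x)$ in $Y_\lambda$. This is again a bimodule map. Taking homogeneous parts commutes with composing and tensoring with homogeneous maps.

**Permutation bimodules.** For a $\Gamma$-set $\Omega$, put $E(\Omega):=(K\Omega)[\Gamma]$, and write $(x;a)$ for $x\otimes a$. Then
$$E(\Omega)\otimes_AE(\Omega')=E(\Omega\times\Omega'),\qquad (x;g)\otimes(y;h)=(x,gy;gh).$$
For $E=E(\Omega)$ there are bimodule maps
$$\pi:E\to A,\ \ (x;a)\mapsto a,\qquad\qquad \delta:E\to E^2,\ \ (x;a)\mapsto(x,x;a).$$

*Definition.* The $\Gamma$-set $\Omega$ is **admissible** if $E(\Omega)$ has a $\Lambda$-grading for which $\pi$ is homogeneous.

A group *virtually* fixes or centralizes an element if a subgroup of finite index does so. The following observation is used repeatedly.

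**(P)** Let $f:E(\Omega)\to E(\Omega')$ be a bimodule map. If $(y;g)$ occurs in $f(x;1)$, then the stabilizer $\Gamma_x$ virtually fixes $y$ and virtually centralizes $g$.

Indeed, conjugation by $\Gamma_x$ permutes the finite support of $f(x;1)$. The same argument applies to maps of permutation modules, and to modules induced from characters of the stabilizers.

**Colinear maps.** A basis element $\xi=(x_1,\dots,x_k;g)$ of $E^k$ has *first label* $x_1$ and *last label* $g^{-1}x_k$. Applying $\delta$ to the first, respectively the last, tensor factor sends $\xi$ to $(x_1;1)\otimes\xi$, respectively to $\xi\otimes(g^{-1}x_k;1)$. Therefore a bimodule map $f:E^k\to E^l$ preserves first labels iff
$$(\delta\otimes1)f=(1\otimes f)(\delta\otimes1),$$
and it preserves last labels iff $(1\otimes\delta)f=(f\otimes1)(1\otimes\delta)$. We then call $f$ **left**, respectively **right, colinear**.

**Lemma 2.1.** *Suppose that $E$ has a $\Lambda$-grading such that $\delta$ is homogeneous and $c_\Lambda\delta=\delta$. If $f:E^2\to E^2$ and $m:E^2\to E$ are homogeneous and left colinear, then $c_\Lambda fc_\Lambda$ and $mc_\Lambda$ are right colinear. The same holds with left and right exchanged.*

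*Proof.* All the maps are homogeneous, so it suffices to look at the components of degree $1$. There $\delta$ is a cocommutative comultiplication on the vector space $E_1$, and $c_\Lambda$ is the usual flip. Reversing the order of the tensor factors turns one colinearity equation into the other. $\square$

## 3. A criterion for two group bases to be conjugate

Every subgroup of finite index in $\Gamma$ is Zariski dense in $\mathrm{PGL}_n$, so all nontrivial conjugacy classes of $\Gamma$ are infinite. No other property of $\Gamma$ is used in this section. It implies that only scalars in $A\otimes\cdots\otimes A$ commute with all the elements $g\otimes\cdots\otimes g$, $g\in\Gamma$. In particular, the centre of $A$ is $K$.

Let $\Delta_G:A\to A\otimes A$ be the algebra homomorphism with $\Delta_G(g)=g\otimes g$ for $g\in G$.

**Proposition 3.1.** *Suppose that $J\in(A\otimes A)^*$ satisfies $\Delta_\Lambda(a)J=J\Delta_\Gamma(a)$ for all $a\in A$. Then $\Lambda=u\Gamma u^{-1}$ for some $u\in A^*$.*

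*Proof.* Rescale $J$ so that $(\varepsilon\otimes\varepsilon)(J)=1$, and let $J_{21}$ be $J$ with its factors interchanged. Then
$$(\varepsilon\otimes1)(J)=1,\qquad J_{21}=J,\qquad(\Delta_\Lambda\otimes1)(J)\,(J\otimes1)=(1\otimes\Delta_\Lambda)(J)\,(1\otimes J).$$
Indeed, in each equation both sides are units intertwining the iterated comultiplications of $\Gamma$ and $\Lambda$. So they differ by a scalar, and the augmentation shows that this scalar is $1$. Thus $\nabla(a):=\Delta_\Lambda(a)J$ makes $A$ a cocommutative coalgebra with counit $\varepsilon$. Moreover,
$$\nabla(\lambda ag)=(\lambda\otimes\lambda)\nabla(a)(g\otimes g),\qquad\lambda\in\Lambda,\ g\in\Gamma.$$

Assume first that $K$ is algebraically closed. Then the set $B:=\{u\ne0\mid\nabla(u)=u\otimes u\}$ is nonempty and linearly independent. It is stable under $\Lambda$ on the left and $\Gamma$ on the right, so its span $I$ is an ideal. Fix $u\in B$. The element $\Delta_\Lambda(u)=(u\otimes u)J^{-1}$ annihilates $(A/I)\otimes A$, which is a free $A$-module via $\Delta_\Lambda$. Hence $I=A$, and $B$ is a basis of $A$.

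The spaces $A\otimes_AK$ and $K\otimes_AA$ are one-dimensional, so each of the groups $\Gamma$ and $\Lambda$ is transitive on $B$. The two actions commute. Hence all points of $B$ have the same stabilizer in $\Gamma$, and this stabilizer is normal. It is finite, since it preserves the support of $u$, and so it is trivial. Therefore $a\mapsto ua$ is a bijection of $A$. Thus $u$ is a unit, and $\Lambda u=B=u\Gamma$.

For arbitrary $K$ we obtain such a unit $u$ over the algebraic closure. The linear equations $(ugu^{-1})x=xg$, $g\in\Gamma$, have coefficients in $K$, and their solutions are the scalar multiples of $u$. So a nonzero multiple of $u$ lies in $A$, and it is a unit of $A$. $\square$

**Proposition 3.2.** *Let $\Omega_1$ and $\Omega_2$ be $\Gamma$-sets, each containing a finite subset with trivial pointwise stabilizer. Suppose that $E(\Omega_1)$ and $E(\Omega_2)$ have $\Lambda$-gradings such that $c_\Lambda=c_\Gamma$ on $E(\Omega_1)\otimes_AE(\Omega_2)$. Then $\Lambda=u\Gamma u^{-1}$ for some $u\in A^*$.*

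*Proof.* Let $X=E(\Omega_1)^k$ and $Y=E(\Omega_2)^k$. For large $k$, each of the modules $U:=\overline X$ and $V:=\overline Y$ has a direct summand isomorphic to $A$. The flip of $X\otimes_AY$ is a composite of flips of adjacent factors, so $c_\Lambda=c_\Gamma$ on $X\otimes_AY$.

By (G3), there are isomorphisms
$$\beta_G:X\otimes_AV\to U\otimes V,\qquad\beta_G':Y\otimes_AU\to V\otimes U,$$
where $A$ acts on the targets via $\Delta_G$. The first commutes with $\mathrm{End}_A(V)$ and the second with $\mathrm{End}_A(U)$. The reduction of $c_G$ is $(\beta'_G)^{-1}\tau\beta_G$, where $\tau$ is the usual flip of vector spaces. Hence
$$\varphi:=\beta_\Lambda\beta_\Gamma^{-1}=\tau^{-1}\beta'_\Lambda(\beta'_\Gamma)^{-1}\tau$$
commutes with both $\mathrm{End}_A(V)$ and $\mathrm{End}_A(U)$. So $\varphi$ restricts to a bijection of the summand $A\otimes A$ of $U\otimes V$ which commutes with all right multiplications. This restriction is left multiplication by a unit $J$. Since $\varphi\Delta_\Gamma(a)=\Delta_\Lambda(a)\varphi$, Proposition 3.1 applies. $\square$

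## 4. The Tits building as a complex of bimodules

**The Steinberg module.** Let $C_j$ be the $K$-space with basis the flags of $j+1$ proper nonzero subspaces of $F^n$. These spaces form the chain complex $C$ of the Tits building. By the Solomon–Tits theorem there is an exact sequence
$$0\to\mathrm{St}\to C_{n-2}\to\cdots\to C_0\to K\to0, \tag{1}$$
which defines the Steinberg module $\mathrm{St}=\mathrm{St}(F^n)$. For a one-dimensional space $V$ we put $\mathrm{St}(V)=K$. Let $\omega\in\mathrm{Ext}^{n-1}_A(K,\mathrm{St})$ be the class of (1).

Let $D=(V_0,\dots,V_{j+1})$ be an ordered decomposition of $F^n$ into a direct sum of nonzero subspaces, and let $\Gamma_D$ be its stabilizer. Put
$$\mathrm{St}_D:=\bigotimes_i\mathrm{St}(V_i),\qquad\nu(D):=e\sum_{a<b}\dim V_a\dim V_b,\qquad d:=e\binom n2+(n-1)\rho.$$
We use the following two theorems.

- (Borel–Serre [BS, §11.4]; see [PS] for orientations.) *The group $\Gamma_D$ is of type $FP_\infty$ and is a virtual duality group of dimension $d-\nu(D)$. Its dualizing module $H^{d-\nu(D)}(\Gamma_D,K\Gamma_D)$ is $\mathrm{St}_D\otimes\chi_D$, where $\chi_D:\Gamma_D\to\{\pm1\}$ is the orientation character. For $\Gamma$ itself the dimension is $d$ and the dualizing module is $\mathrm{St}$.* In particular [BE], $H^i(\Gamma_0,V)\simeq H_{d-i}(\Gamma_0,\mathrm{St}\otimes V)$ for each torsion-free subgroup $\Gamma_0$ of finite index in $\Gamma$.
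- (Reeder [Re, Proposition 1.1]; see also [APS, §2.2].) *If $P$ is a parabolic subgroup of $\mathrm{GL}_n(F)$ with Levi subgroup $L=\prod_i\mathrm{GL}(V_i)$, then the restriction of $\mathrm{St}$ to $P$ is $\mathrm{Ind}_L^P\mathrm{St}_D$.*

Put $M_D:=A\otimes_{K\Gamma_D}\mathrm{St}_D$ and $N_D:=\chi_D\otimes_{K\Gamma_D}A$.

**Lemma 4.1.**

1. *With the diagonal action of $\Gamma$, $\mathrm{St}\otimes C_j\simeq\bigoplus_DM_D$, where $D$ runs through representatives of the $\Gamma$-orbits of decompositions with $j+2$ terms.*
2. *The module $M_D$ is of type $FP_\infty$. The right module $\mathrm{Ext}^i_A(M_D,A)$ is $N_D$ for $i=d-\nu(D)$ and is zero otherwise.*

*Proof.* 1. Reeder's theorem gives
$$\mathrm{St}\otimes K[\mathrm{GL}_n(F)/P]\simeq\mathrm{Ind}_L^{\mathrm{GL}_n(F)}\mathrm{St}_D.$$
Sum over the types of flags and restrict to $\Gamma$.

2. Let $S=\Gamma_D$. Over a torsion-free subgroup of finite index in $S$, the module $K$ has a finite resolution by finitely generated projectives. Its dual is such a resolution of the dualizing module, and dualizing again returns $K$. Type $FP_\infty$, and the property that the derived biduality map is an isomorphism, can both be checked on a subgroup of finite index. Thus $\mathrm{St}_D$ is of type $FP_\infty$ over $KS$, and $\mathrm{Ext}^*_{KS}(\mathrm{St}_D\otimes\chi_D,KS)$ is $K$, placed in degree $d-\nu(D)$. Now twist by $\chi_D$ and induce to $\Gamma$. $\square$

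**Lemma 4.2.** *Let $D$ have $j+2$ terms, $j\ge0$.*

1. *$\nu(D)\ge j+2$.*
2. *If $n\ge3$, then $\nu(D)-j\ge e(n-1)$, with equality iff $D$ consists of a line and a hyperplane.*

*Proof.* For fixed $j$, the number $\nu(D)$ is smallest exactly when at most one term has dimension greater than $1$. So
$$\nu(D)\ge e(n-1)+e(n-2)+\cdots+e(n-1-j).$$
All the summands are positive. By $(*)$, the first is at least $2$, and so is $e(n-2)$ when $n\ge3$. Both statements follow. $\square$

**The dualizing bimodule.** Put $\Theta:=\mathrm{Ext}^d_{A^{\mathrm{env}}}(A,A^{\mathrm{env}})$.

**Proposition 4.3.**

1. *$\mathrm{St}[\Gamma]\simeq\Theta\simeq\mathrm{St}[\Lambda]$.*
2. *The complexes $C[\Gamma]$ and $C[\Lambda]$ are isomorphic in the derived category of bimodules.*
3. *If $n=2$, then the $\Gamma$-set $\mathbb P^1(F)$ is admissible.*

*Proof.* 1. Let $P_\bullet$ be a resolution of $K$ by finitely generated projective $A$-modules. Then $P_\bullet[G]$ is a projective resolution of the bimodule $A$, and
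$$\mathrm{Hom}(P_\bullet[G],A^{\mathrm{env}})=\mathrm{Hom}_A(P_\bullet,A)\otimes_{KG}K[G\times G].$$
So $\Theta$ has a $G$-grading, with left reduction $\mathrm{Ext}_A^d(K,A)$. For $G=\Gamma$ this gives $\Theta\simeq\mathrm{St}[\Gamma]$, and hence $\overline\Theta=\mathrm{St}$. For $G=\Lambda$, (G1) now gives an isomorphism $\Theta\simeq\mathrm{St}[\Lambda]$ which induces the same identification of $\overline\Theta$ with $\mathrm{St}$.

2. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index in $\Gamma$. By Lemmas 4.1.(1) and 4.2.(1), the $\Gamma_0$-module $\mathrm{St}\otimes C_j$ is a direct sum of modules induced from subgroups of cohomological dimension at most $d-j-2$. So, for every $\Gamma$-module $V$,
$$H^i(\Gamma_0,C_j\otimes V)=H_{d-i}(\Gamma_0,\mathrm{St}\otimes C_j\otimes V)=0\qquad(i\le j+1).$$
By the Hochschild–Serre spectral sequence, $H^i(\Gamma,C_j\otimes V)=0$ in the same range. Dimension shifting along (1) shows that the connecting map
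$$V^\Gamma\to H^{n-1}(\Gamma,\mathrm{St}\otimes V)$$
is bijective. Taking $V=K$ gives $\omega\ne0$. Taking $V=A^{ad}$, whose invariants are $K$, shows that $\mathrm{Ext}^{n-1}_{A^{\mathrm{env}}}(A,\Theta)$ is one-dimensional.

Apply $W\mapsto W[G]$ to (1). By statement 1 this gives two classes $\omega_\Gamma$ and $\omega_\Lambda$ in that one-dimensional space. All the terms are free right modules, so the functor $-\otimes^{\mathbf L}_AK$ sends both classes to $\omega\neq0$. Hence $\omega_\Gamma=\omega_\Lambda$. The complexes $C[\Gamma]$ and $C[\Lambda]$ are therefore shifted cones of the same morphism.

3. For $n=2$, the equality $\omega_\Gamma=\omega_\Lambda$ gives an isomorphism $C_0[\Gamma]\simeq C_0[\Lambda]$ which commutes with the maps to $A$. $\square$

## 5. The bimodules of lines and hyperplanes

In this section $n\ge3$ and $t:=d-e(n-1)$. Let $\mathcal P$ be the set of pairs $x=(p,H)$, where $p$ is a line, $H$ is a hyperplane and $F^n=p\oplus H$. We identify the stabilizer of $x$ in $\mathrm{PGL}_n(F)$ with $\mathrm{GL}(H)$, by choosing representatives that act trivially on $p$. Then $\Gamma_x$ is an arithmetic subgroup of $\mathrm{GL}(H)$. Let $Z_x$ be the group of scalars in $\Gamma_x$; it is finitely generated and central in $\Gamma_x$. For the standard facts on arithmetic groups used below, see [PR, Chapter 4].

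An orbit $\Omega=\Gamma x\subseteq\mathcal P$ is called **regular** if $Z_x$ is torsion-free.

**Lemma 5.1.**

1. *The only proper nonzero subspaces virtually fixed by $\Gamma_x$ are $p$ and $H$. The elements of $\Gamma$ virtually centralized by $\Gamma_x$ are those of $Z_x$.*
2. *There are infinitely many orbits in $\mathcal P$, and all but finitely many are regular.*

*Proof.* 1. The Zariski closure over $F$ of a subgroup of finite index in $\Gamma_x$ contains $\mathrm{SL}(H)$, and $\dim H\ge2$. This gives the first claim. An element centralizing such a subgroup must therefore preserve $p$ and $H$, and it is scalar on $H$.

2. The index of $(p\cap\mathcal O^n)\oplus(H\cap\mathcal O^n)$ in $\mathcal O^n$ is an unbounded $\mathrm{SL}_n(\mathcal O)$-invariant function on $\mathcal P$. By commensurability, $\Gamma$ has infinitely many orbits. A nontrivial element of $Z_x$ determines $x$ through its eigenspaces, and an arithmetic group has only finitely many conjugacy classes of elements of finite order. $\square$

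**A $\Lambda$-grading on one orbit.** For an orbit $\Omega=\Gamma x$, regard $x$ as a decomposition of $F^n$ and put $N_\Omega:=N_x$ and $Z_\Omega:=Z_x$. Let $L_\Omega$ be the $\Gamma$-graded bimodule, and $L'_\Omega$ the $\Lambda$-graded bimodule, with left reduction $N_\Omega$. Thus $L_\Omega=(\mathrm{Ind}_{\Gamma_x}^\Gamma\chi_x)[\Gamma]$. By (P) and Lemma 5.1.(1),
$$\mathrm{End}(L_\Omega)=KZ_\Omega,\qquad\mathrm{End}_A(N_\Omega)=K, \tag{2}$$
and there are no nonzero maps $L_\Omega\to L_{\Omega'}$ or $N_\Omega\to N_{\Omega'}$ for $\Omega\ne\Omega'$.

**Proposition 5.2.** *There is a regular orbit $\Omega$ such that $L_\Omega\simeq L'_\Omega$.*

*Proof.* By Proposition 4.3.(2), the complex $\mathcal X:=\Theta\otimes_AC[G]$ is independent of $G$ in the derived category. It is a complex of $G$-graded bimodules. Its reduction is $\Theta\otimes_AC$, which is $\mathrm{St}\otimes C$ with the diagonal action of $\Gamma$. So, for both choices of $G$, its term in degree $j$ is $\bigoplus_DM_D[G]$, with $D$ as in Lemma 4.1.(1).

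Let $Y$ be an injective bimodule, and regard $Y^{ad}$ as a right $KG$-module. Since $Y^{ad}$ is injective and $M_D$ is of type $FP_\infty$,
$$\mathrm{Tor}_i^{A^{\mathrm{env}}}(Y,M_D[G])=\mathrm{Tor}_i^A(Y^{ad},M_D)=\mathrm{Hom}_A(\mathrm{Ext}^i_A(M_D,A),Y^{ad}).$$
By Lemma 4.1.(2), the summand $M_D[G]$ contributes to $\mathrm{Tor}_*^{A^{\mathrm{env}}}(Y,\mathcal X)$ only in total degree $d-\nu(D)+j$. By Lemma 4.2.(2), this degree is $t$ for the decompositions $(p,H)$ and $(H,p)$, and is less than $t$ for all others. The former summands lie in degree $0$, so they form a subcomplex, and the quotient complex contributes nothing in total degrees $\ge t$. Hence
$$\mathrm{Tor}_t^{A^{\mathrm{env}}}(Y,\mathcal X)=\bigoplus_\Omega\mathrm{Hom}_A(N_\Omega,Y^{ad})^{\oplus2}.$$
Comparing the two choices of $G$, we obtain a natural isomorphism
$$\bigoplus_\Omega\mathrm{Hom}(L_\Omega,Y)^{\oplus2}\simeq\bigoplus_\Omega\mathrm{Hom}(L'_\Omega,Y)^{\oplus2}. \tag{3}$$
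Both sides are left exact in $Y$, so (3) extends naturally to all bimodules $Y$.

By Yoneda's lemma, the split inclusion of the functor $\mathrm{Hom}(L'_\Omega,-)$ into the left side of (3) factors through a finite subsum. So $L'_\Omega$ is a direct summand of a finite direct sum of bimodules $L_{\Omega'}$. By (2) and the absence of maps between different orbits,
$$L'_\Omega\simeq\bigoplus_{\Omega'}L_{\Omega'}\otimes_{KZ_{\Omega'}}P_{\Omega,\Omega'}, \tag{4}$$
where the $P_{\Omega,\Omega'}$ are finitely generated projective $KZ_{\Omega'}$-modules.

Now put $Y=L_{\Omega'}$ in (3). The left side is a finitely generated $KZ_{\Omega'}$-module. So, for fixed $\Omega'$, only finitely many $P_{\Omega,\Omega'}$ are nonzero. By Lemma 5.1.(2), we can choose $\Omega$ so that only regular orbits $\Omega'$ occur in (4). For these orbits $KZ_{\Omega'}$ is a Laurent polynomial algebra, so $P_{\Omega,\Omega'}$ has a constant rank $r_{\Omega'}$. The left reduction of (4) is
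$$N_\Omega\simeq\bigoplus_{\Omega'}N_{\Omega'}^{\oplus r_{\Omega'}}.$$
By (2) and the absence of maps between different orbits, $r_\Omega=1$ and all other ranks vanish. In particular, $\Omega$ is regular. A projective module of rank one over a Laurent polynomial algebra is free, so $L'_\Omega\simeq L_\Omega$. $\square$

Fix such an orbit $\Omega$, and put $L:=L_\Omega$, $Z:=Z_\Omega$ and $E:=E(\Omega)$. The next lemma removes the orientation character.

**Lemma 5.3.** *The bimodule $E$ has a $\Lambda$-grading such that $\pi$ and $\delta$ are homogeneous and $c_\Lambda\delta=\delta$.*

*Proof.* Give $L$ a $\Lambda$-grading by Proposition 5.2. Let $L^{(k)}$ be the direct summand of $L^k$ supported on the diagonal of $\Omega^k$. Since $\chi_x^2=1$, we have $L^{(2)}\simeq E$, and there is a split injection $\iota:L\to L^3$ with image $L^{(3)}$.

By (P), every map $L\to L^3$ has the form $\iota z$ with $z\in KZ=\mathrm{End}(L)$. The homogeneous map with reduction $\overline\iota$ is split injective, by (G1). So the corresponding $z$ is a unit of the commutative ring $KZ$. Therefore $L^{(3)}$ is a $\Lambda$-graded sub-bimodule of $L^3$.

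For a sub-bimodule $X$ of $L^2\otimes_AL$, let $s(X)\subseteq L^2$ be the sum of the spaces $(1\otimes\varphi)(X)$ over all left module maps $\varphi:L\to A$. Suppose that $X$ is $G$-graded, and let $\{v_i\}$ be a basis of $L_1$. Each element of $X_1$ is a sum $\sum y_i\otimes v_i$ with $y_i\in(L^2)_1$. The values $\varphi(v_i)$ are arbitrary, so $s(X)$ is the bimodule generated by all these $y_i$. For $G=\Gamma$ this shows that $s(L^{(3)})=L^{(2)}$. For $G=\Lambda$ it shows that this bimodule is $\Lambda$-graded. Thus $E$ has a $\Lambda$-grading.

By (P), the homogeneous maps with reductions $\overline\delta$ and $\overline\pi$ are $\delta z$ and $\pi z'$, where $z,z'\in KZ=\mathrm{End}(E)$. The reduction of $z$ is the scalar $\varepsilon(z)$, so $\varepsilon(z)=\varepsilon(z')=1$. The composite $(1\otimes\pi z')\delta z=zz'$ is homogeneous with reduction $1$. Hence $zz'=1$.

Transport the grading along the automorphism $z'$. Then $\pi$ becomes homogeneous, and the same computation for the new grading shows that $\delta$ is homogeneous. Finally, $c_\Lambda\delta=\delta z''$ for some $z''\in KZ$, and the identity $(\pi\otimes1)c_\Lambda=1\otimes\pi$ gives $z''=1$. $\square$

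**Stabilizers of two points.** For $x_i=(p_i,H_i)\in\Omega$, $i=1,2$, write $p_i=Fv_i$ and $H_i=\ker\ell_i$. Let $R\subseteq\Omega^2$ be the set of pairs $(x_1,x_2)$ for which the $2\times2$ matrix $(\ell_i(v_j))$ is singular. Let $R_0\subseteq R$ be the set of pairs with $p_1=p_2$.

**Lemma 5.4.** *Let $S=\Gamma_{x_1}\cap\Gamma_{x_2}$.*

1. *If $(x_1,x_2)\notin R$, then the virtual cohomological dimension of $S$ is less than $t-\rho$.*
2. *If $(x_1,x_2)\in R$, then the elements of $\Gamma_{x_2}$ virtually centralized by $S$ form a free abelian group $T$ of finite rank.*
3. *If $(x_1,x_2)\in R_0$, then $S$ contains a torsion-free polycyclic group of Hirsch length $t-\rho$. Moreover, $p'=p_1$ for every $(p',H')\in\mathcal P$ virtually fixed by $S$.*

*Proof.* 1. The group $S$ preserves the decomposition $D=(p_1,p_2,H_1\cap H_2)$, and
$$d-\nu(D)=t-e(n-2)<t-\rho.$$

2. The diagonal entries of the singular matrix are nonzero, so we can rescale to make all $\ell_i(v_j)=1$. Put $w:=v_1-v_2\in H_2$ and $\mu:=\ell_1|_{H_2}$. Then $S$ is the stabilizer of $w$ and $\mu$ in $\Gamma_{x_2}\subseteq\mathrm{GL}(H_2)$. Since $\mu(w)=0$, some maximal unipotent subgroup $U$ of $\mathrm{GL}(H_2)$ fixes both $w$ and $\mu$.

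Subgroups of finite index in $S\cap U$ are Zariski dense in $U$. So $T$ lies in the centralizer of $U$, which is the product of the scalars and the centre of $U$. Thus $T$ is an abelian subgroup of an arithmetic group, and hence is finitely generated. Its elements of finite order are scalars, and they are trivial because $\Omega$ is regular.

3. Here $w=0$. In a suitable basis of $H_2$, the stabilizer of $\mu$ contains all invertible upper triangular matrices with last diagonal entry $1$. An arithmetic subgroup of this triangular group is polycyclic, of Hirsch length
$$e\binom{n-1}2+(n-2)\rho=t-\rho,$$
and it has a torsion-free subgroup of finite index.

If $x_1=x_2$, the last claim follows from Lemma 5.1.(1). Otherwise put $H_0:=H_1\cap H_2$, and let $S'$ be a subgroup of finite index in $S$ that fixes $(p',H')$. The group $S'$ contains transvections with axis $p_1+H_0$ whose centres span $H_0$. Hence $p'\subseteq p_1+H_0$ and $H_0\subseteq H'$. Since $p'\not\subseteq H'$, we have $p'=F(v_1+w')$ with $w'\in H_0$, and $S'$ fixes $w'$. But $S'$ acts on $H_0$ through an arithmetic subgroup of $\mathrm{GL}(H_0)$. By $(*)$, either $\dim H_0\ge2$ or $\rho>0$, so such a group fixes no nonzero vector. Thus $w'=0$. $\square$

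**Lemma 5.5.** *Let $R'$ be a $\Gamma$-stable subset of $R$. Let $h$ be an idempotent endomorphism of $E(R')$ which preserves last labels. If $\overline h=0$, then $h=0$.*

*Proof.* Fix $(x_1,x_2)\in R'$, and let $S$ and $T$ be as in Lemma 5.4.(2). Let $M$ be the span of those basis elements $(y_1,y_2;g)$ of $E(R')$ which have last label $x_2$ and are virtually fixed by $S$ under conjugation. Then $(x_1,x_2;1)\in M$ and $hM\subseteq M$.

Right multiplication by $T$ permutes this basis of $M$ freely, so $M$ is a free $KT$-module, and $h$ is $KT$-linear on it. Suppose that $(y_1,y_2;g)$ and $(y_1,y_2;g')$ both lie in $M$. Then $g^{-1}g'$ fixes $x_2$ and is virtually centralized by $S$, so it lies in $T$. Hence the kernel of the reduction map $M\to KR'$ is $MI$, where $I$ is the augmentation ideal of $KT$.

Since $\overline h=0$, we have $hM\subseteq MI$. Therefore $hM=h^kM\subseteq MI^k$ for all $k$. The algebra $KT$ is a Laurent polynomial algebra, so $\bigcap_kI^k=0$ and $hM=0$. Thus $h$ annihilates every generator $(x_1,x_2;1)$ of $E(R')$. $\square$

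**Proposition 5.6.** *Let $(p,H)\in\Omega$. Then the $\Gamma$-sets $\Gamma p$ and $\Gamma H$ are admissible.*

*Proof.* Passing to the dual space exchanges lines and hyperplanes, so it suffices to treat $\Gamma p$. Grade $E$ as in Lemma 5.3. The bimodule $E(\Gamma p)$ is the cokernel of
$$\pi\otimes1-1\otimes\pi:E(R_0)\to E.$$
It therefore suffices to show that $E(R_0)$ is a $\Lambda$-graded sub-bimodule of $E^2$. We do this by constructing a homogeneous idempotent with this image. By (P) and Lemma 5.4.(3), every endomorphism of $E^2$ preserves $E(R_0)$, and every endomorphism of its reduction $K\Omega^2$ preserves $KR_0$.

*Step 1: the idempotent $f$.* Let $q$ be the projection of $E^2$ onto $E(R_0)$ along $E(\Omega^2\setminus R_0)$. It is left colinear. Let $q'$ be the homogeneous idempotent with $\overline{q'}=\overline q$. The maps $(\delta\otimes1)q'$ and $(1\otimes q')(\delta\otimes1)$ are homogeneous. Their reductions do not change when $q'$ is replaced by $q$, so these reductions are equal. By (G1), $q'$ is left colinear.

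By Lemma 2.1, the homogeneous idempotent $f:=c_\Lambda q'c_\Lambda$ is right colinear. Since the involution $\overline{c_\Lambda}$ preserves $KR_0$, the image of $\overline f$ is $KR_0$. So $\mathrm{im}(f)\simeq(KR_0)[\Lambda]$.

*Step 2: $\mathrm{im}(f)\subseteq E(R)$.* By Lemma 5.4.(3), $(KR_0)[\Lambda]$ is a quotient of a direct sum of bimodules $X=(K[\Gamma/U])[\Lambda]$, where $U$ is torsion-free polycyclic of Hirsch length $t-\rho$. Such a group $U$ is a Poincaré duality group of that dimension. By (G2) for $\Lambda$, for every projective bimodule $Q$,
$$\mathrm{Ext}^i_{A^{\mathrm{env}}}(X,Q)=H^i(U,Q^{ad})=0\qquad(i<t-\rho),$$
because $Q^{ad}$ is a projective $A$-module. By dimension shifting, $\mathrm{Hom}(X,Y)=0$ whenever $Y$ has projective dimension less than $t-\rho$.

If $S'$ has finite index in $S$, then $K[\Gamma/S]$ embeds in $K[\Gamma/S']$. Taking $S'$ torsion-free and using Lemma 5.4.(1), we see that $E(\Omega^2\setminus R)$ embeds in a bimodule of projective dimension less than $t-\rho$. So the projection of $\mathrm{im}(f)$ to $E(\Omega^2\setminus R)$ is zero.

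*Step 3: $\mathrm{im}(f)=E(R_0)$.* Consider the idempotent induced by $1-f$ on $E(R_0)$, and the idempotent induced by $f$ on $E(R)/E(R_0)=E(R\setminus R_0)$. Both preserve last labels, and both have zero reduction. By Lemma 5.5 they vanish. So $f$ is the identity on $E(R_0)$, and
$$\mathrm{im}(f)=f(E(R))\subseteq E(R_0).\qquad\square$$

## 6. The group bases of the algebra $K\Gamma$

**Theorem 6.1.** *Every group basis of $K\Gamma$ is equal to $\{\chi(g)ugu^{-1}\mid g\in\Gamma\}$ for some $u\in(K\Gamma)^*$ and $\chi\in\mathrm{Hom}(\Gamma,K^*)$.*

*Proof.* Replacing each element $\lambda$ of a group basis by $\varepsilon(\lambda)^{-1}\lambda$ gives a normalized group basis $\Lambda$. We have to show that $\Lambda$ is conjugate to $\Gamma$. We verify the hypotheses of Proposition 3.2.

**The case $n\ge3$.** Let $\Omega_1$ and $\Omega_2$ be the admissible orbits of lines and of hyperplanes given by Proposition 5.6. Each is Zariski dense in its projective space. So each contains a projective frame, whose pointwise stabilizer is trivial.

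Let $p\in\Omega_1$ and $H\in\Omega_2$ be arbitrary. The group $\Gamma_p\cap\Gamma_H$ virtually fixes no line other than $p$ and no hyperplane other than $H$. For $p\not\subseteq H$ this is Lemma 5.1.(1). For $p\subseteq H$, the group contains an arithmetic subgroup of the unipotent group of a complete flag through $p$ and $H$, and that subgroup virtually fixes only the members of the flag.

By (P), $c_\Lambda(p,H;1)=(H,p;a)$ for some $a\in A$. Both maps $\pi$ are homogeneous, so $(\pi\otimes\pi)c_\Lambda=\pi\otimes\pi$. Hence $a=1$, and $c_\Lambda=c_\Gamma$.

**The case $n=2$.** Take $\Omega_1=\Omega_2=\mathbb P^1(F)$. Three distinct points have trivial pointwise stabilizer. Grade $E:=E(\mathbb P^1(F))$ by Proposition 4.3.(3), so that $\pi$ is homogeneous. Since $\rho>0$, the stabilizers have the following properties.

(a) The group $\Gamma_x$ virtually fixes only $x$ and virtually centralizes only $1$.

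(b) For $x\ne y$, the group $\Gamma_x\cap\Gamma_y$ contains a diagonalizable element of infinite order. So it virtually fixes only $x$ and $y$, and every element that it virtually centralizes fixes $x$ and $y$.

By (a) and (P), $\delta$ is the only right inverse of $1\otimes\pi:E^2\to E$. The homogeneous part of $\delta$ is a right inverse, and so is $c_\Lambda\delta$. Hence $\delta$ is homogeneous and $c_\Lambda\delta=\delta$.

Define $m:E^2\to E$ by $m(x,x;g)=(x;g)$ and $m(x,y;g)=0$ for $x\ne y$. This is the only left inverse of $\delta$ which is both left and right colinear. Indeed, such a map sends $(x,y;1)$, $x\neq y$, to a combination of elements $(x;g)$ with $g^{-1}x=y$, and (b) and (P) exclude all of these. The homogeneous part of $m$ has the same properties as $m$, so $m$ is homogeneous. By Lemma 2.1, $mc_\Lambda$ also has these properties, so $mc_\Lambda=m$.

Let $x\ne y$. By (b), (P) and the equality $mc_\Lambda=m$,
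$$c_\Lambda(x,y;1)=(x,y;a)+(y,x;b)$$
for some $a,b\in A$. The identity $(1\otimes\pi)c_\Lambda=\pi\otimes1$ gives $a=0$ and $b=1$. Together with $c_\Lambda\delta=\delta$, this proves that $c_\Lambda=c_\Gamma$. $\square$

## 7. The group $\mathrm{Aut}_{K\text{-alg}}(K\Gamma)$ and the isomorphism problem

Let $\widehat\Gamma:=\mathrm{Hom}(\Gamma,K^*)$. The automorphisms $g\mapsto\chi(g)\alpha(g)$ of $K\Gamma$, where $\chi\in\widehat\Gamma$ and $\alpha\in\mathrm{Aut}(\Gamma)$, form a group $\widehat\Gamma\rtimes\mathrm{Aut}(\Gamma)$.

**Theorem 7.1.**

1. $\mathrm{Aut}_{K\text{-alg}}(K\Gamma)=\mathrm{Inn}(K\Gamma)\cdot(\widehat\Gamma\rtimes\mathrm{Aut}(\Gamma))$.
2. $\mathrm{Inn}(K\Gamma)\cap(\widehat\Gamma\rtimes\mathrm{Aut}(\Gamma))=\mathrm{Inn}(\Gamma)$.
3. $\mathrm{Out}(K\Gamma)\simeq\widehat\Gamma\rtimes\mathrm{Out}(\Gamma)$.

*Proof.* 1. The image of $\Gamma$ under an automorphism is a group basis. Apply Theorem 6.1.

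2. Suppose that $ugu^{-1}=\chi(g)\alpha(g)$ for all $g\in\Gamma$. Applying $\varepsilon$ gives $\chi=1$. The finite support of $u$ is stable under the action $h\mapsto\alpha(g)hg^{-1}$ of $\Gamma$. So, for $h$ and $h'$ in this support, $h^{-1}h'$ has a finite conjugacy class, and hence $h=h'$. Thus $u\in K^*\Gamma$.

3. This follows from statements 1 and 2. $\square$

**Corollary 7.2.** *Every normalized group basis $\Lambda$ of $\mathbb Z\Gamma$ is conjugate to $\Gamma$ by a unit of $\mathbb Z\Gamma$.*

*Proof.* By Theorem 6.1, $\Lambda=u\Gamma u^{-1}$ with $u\in(\mathbb Q\Gamma)^*$. Rescale $u$, and choose $k\in\mathbb Q^*$, so that each of $u$ and $v:=ku^{-1}$ has integer coefficients with greatest common divisor $1$. Then $k=uv$ is an integer and $u\Gamma v=k\Lambda$.

If a prime $\ell$ divided $k$, the nonzero images of $u$ and $v$ in $\mathbb F_\ell\Gamma$ would satisfy $u\,\mathbb F_\ell\Gamma\,v=0$. This contradicts Connell's theorem [Cn], by which the group algebra of a group without nontrivial finite normal subgroups is prime. So $k=\pm1$. $\square$

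**Corollary 7.3.** *Let $G$ be any group.*

1. *If $K'$ is a field and the rings $K\Gamma$ and $K'G$ are isomorphic, then $K\simeq K'$ and $\Gamma\simeq G$.*
2. *If $R$ is a nonzero commutative ring and the $R$-algebras $R\Gamma$ and $RG$ are isomorphic, then $\Gamma\simeq G$.*

*Proof.* 1. The centre of $K'G$ is isomorphic to $K$, so it is a field extension of $K'$. The augmentation maps it $K'$-linearly and injectively to $K'$, so it equals $K'$. The isomorphism therefore identifies $K'$ with $K$, and $G$ with a group basis of $K\Gamma$. Apply Theorem 6.1.

2. Reduce modulo a maximal ideal of $R$ and use statement 1. $\square$

**Nontrivial units occur for torsion-free $\Gamma$.** Let $P$ be the group generated by the affine maps
$$(x,y,z)\mapsto(x+1,\,1-y,\,-z),\qquad(x,y,z)\mapsto(-x,\,y+1,\,1-z),$$
regarded as a subgroup of $\mathrm{SL}_4(\mathbb Z)$. This is the Hantzsche–Wendt group, and $KP$ has units outside $K^*P$ for $K=\mathbb F_2$ and $K=\mathbb C$ [G1], [G2].

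The closure of $P$ in $\mathrm{SL}_4(\mathbb Z_2)$ is torsion-free, since each of its elements that is not a translation has an odd translation component along its axis. The nontrivial torsion elements of $\mathrm{SL}_4(\mathbb Z_2)$ form a compact set. So, for large $k$, the product of $P$ and the principal congruence subgroup of level $2^k$ is torsion-free. This product embeds in $\mathrm{PSL}_4(\mathbb Z)$ with finite index. Thus Theorem 6.1 cannot be deduced from triviality of units, even for torsion-free groups.

**The excluded cases.** Some condition like $(*)$ is necessary. The image of the congruence subgroup $\Gamma_0(2)$ in $\mathrm{PSL}_2(\mathbb Z)$ is $\langle a,b\mid a^2=1\rangle$. Its rational group algebra has the automorphism
$$a\mapsto a,\qquad b\mapsto b(2-a),$$
which preserves $\varepsilon$. Composing it with the character $a\mapsto-1$, $b\mapsto1$ gives a character with $b\mapsto3$. An automorphism of the form in Theorem 7.1.(1) which preserves $\varepsilon$ permutes the characters with values in $\{\pm1\}$. So this automorphism is not of that form.

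The only groups of higher rank excluded by $(*)$ are those with $n=3$ and $F$ equal to $\mathbb Q$ or to an imaginary quadratic field. Our proof does not cover them: the last claim of Lemma 5.4.(3) fails for these groups, and for $F=\mathbb Q$ so does Lemma 4.2.(2).

*Question. Does Theorem 6.1 hold for every irreducible lattice in a connected semisimple Lie group of real rank at least two with trivial centre and no compact factors?*
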